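\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, amsfonts}

\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defn}[prop]{Definition}
\newtheorem{thm}[prop]{Theorem}

\newcommand{\pf}{\noindent{\it Proof}.\ }
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathfrak M}
\newcommand{\z}{\mathfrak z}
\newcommand{\Z}{\mathfrak Z}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\n}{\mathfrak n}
\newcommand{\mint}{\otimes_{\min}}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Characterizations of quantum theory]
{Characterizations of complex quantum theory by purification and by reversibility}
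\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a locally tomographic probabilistic theory with countably many
systems which satisfies the purification postulate is complex quantum theory.
The same method determines the state spaces of the locally tomographic theories
with continuous reversibility, and shows that their Bell correlations are quantum.
\end{abstract}
\maketitle

\begin{center}
{\bf Introduction}
\end{center}

A probabilistic theory assigns to each physical system a finite dimensional
convex set of states, and gives a rule for composing systems. In quantum theory
the convex sets are the state spaces of the C*-algebras $M_n(\C)$, and the rule
is the tensor product. A basic problem is to recognize this example by
properties which make no reference to an algebra. One property used in most
solutions is {\it local tomography}: a state of a composite is determined by
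the statistics of measurements on its parts.

A second is the {\it purification postulate} of Chiribella, D'Ariano and
Perinotti \cite{CDP10}. It says that every state is the marginal of a pure
state, which is unique up to a reversible map of the added system. They derived
teleportation, reversible dilation of channels and much else from these two
properties, and their work raised the conjecture that quantum theory is the only
(causal, convex) theory which has both. In \cite{CDP11} they reached quantum
theory after adding three axioms: perfect distinguishability, ideal compression
and pure conditioning. Another derivation from purification, with other
additional postulates, is given in \cite{SSC}. Galley and Masanes \cite{GM}
excluded the alternatives that keep the pure states and the dynamics of quantum
theory. As far as we know, the conjecture itself has remained open. It is the
subject of this paper (see Theorem~\ref{thm:main}).

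A related problem starts from {\it continuous reversibility}, which asks that a
connected group of reversible maps act transitively on the pure states of each
system. Together with local tomography and further axioms, among them one on
subspaces, this yields quantum theory (\cite{Har}, \cite{MM}). Without such
axioms, results have been obtained for state spaces of a prescribed shape.
Qubits which interact reversibly and continuously must compose in the quantum
way \cite{TMSM}, and Euclidean balls can interact in this manner only in
dimension three (\cite{MMPA}, \cite{KM}). The theory containing all
non-signalling correlations has no reversible interactions at all \cite{GMCD}.

Composites also detect associativity in Jordan theory. Hanche-Olsen \cite{HO}
showed that a JB-algebra admitting a suitable tensor product with the hermitian
$2\times2$ matrices comes from a C*-algebra. This leads to quantum theory once
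the cones of states are known to be homogeneous and self-dual \cite{BW}, or
homogeneous with a transitive action on the pure states \cite{BUW}. For recent
characterizations of JB-algebras and C*-algebras by their cones, see \cite{RT}
and \cite{Tie}. In our setting homogeneity is not available.

We follow instead the method by which Neal and Russo \cite{NR03} characterized
ternary rings of operators among operator spaces. They assume that the unit
ball of the doubled space $M_2(A)$ is symmetric, and compress the resulting
triple product to the corners of $M_2(A)$, where conditional expectation
formulas make most terms vanish. The commutator identity of the triple product,
applied across different corners, then becomes the associative law. Here a
composite system takes the place of $M_2(A)$, and order derivations, in the
sense of Connes \cite{Con}, take the place of complete holomorphic vector
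fields. We use those derivations which survive every composition, by analogy
with the completely symmetric part of an operator space \cite{NR14}. Their
compressions are again derivations of this kind, and a single commutator
produces an associative algebra. Two ingredients have other precedents.
Differentiating a probability at one of its zeros is the first step of
\cite{TMSM} and \cite{MMPA}, and the extraction of an associative product from
the bracket of a composite goes back to Grgin and Petersen \cite{GP}.

We will prove the conjecture in Theorem~\ref{thm:main} for all theories with
countably many systems. Countability can be dropped if one nontrivial system has
a purifying system that does not depend on the state, or if one continuous
reversible interaction exists. We do not settle the case of an uncountable
theory with neither property. In Theorem~\ref{thm:second} we show that a theory
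with continuous reversibility consists of independent quantum sectors and a
part which never becomes entangled. No assumption is made on the shape of the
state spaces, on distinguishable states, or on which positive functionals are
measurable. It follows that such a theory has only quantum Bell correlations
(Corollary~\ref{cor:bell}).

The paper is arranged as follows. Section~\ref{sect:prel} fixes the framework.
In section~\ref{sect:compress} we introduce complete order derivations and
compress them. In section~\ref{sect:assoc} we show that interactions generate
full matrix algebras, and that these split off from the state spaces.
Section~\ref{sect:main} contains the two theorems and their consequences.

\section{Preliminaries}\label{sect:prel}

All vector spaces are finite dimensional. A {\bf state space} is a triple
$(V,C,u)$, where $C$ is a closed convex cone spanning the real vector space
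$V\ne0$ and $u$ is a linear functional which is strictly positive on
$C\setminus\{0\}$. The {\bf states} are the elements of the compact convex set
$\{v\in C:u(v)=1\}$, and its extreme points are the {\bf pure} states. The state
space is {\bf trivial} if $\dim V=1$. An isomorphism is a linear bijection
respecting $C$ and $u$. The automorphisms form a compact group. We write $C^*$
for the dual cone.

For a complex Hilbert space $H$, the {\bf quantum state space} $\Q(H)$ consists
of the hermitian operators $\Herm(H)$, the positive operators and the trace. We
put $\Ad U(\rho)=U\rho U^*$, and identify $\Herm(H)\otimes\Herm(H')$ with
$\Herm(H\otimes H')$. The {\bf minimal tensor product} $\mint$ of state spaces
has the cone generated by the products of states, and the product functional.

The next definition lists what we need from the usual operational framework
(see \cite{CDP10}). Local tomography is built into it as the first equality in
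(i).

\begin{defn}\label{defn:theory}
A {\bf theory} is a set of {\bf systems} with an associative composition
$(A,B)\mapsto AB$. Each system $A$ has a state space $(V_A,C_A,u_A)$, a closed
convex cone $E_A\subset C_A^*$ of {\bf effects} with $u_A$ in its interior, and
a group $G_A$ of automorphisms of the state space which preserve $E_A$, the
{\bf reversible maps}. These satisfy:
\begin{description}
\item[(i)] $V_{AB}=V_A\otimes V_B$, associatively, and $u_{AB}=u_A\otimes u_B$.
A permutation of tensor factors carries the cone of $A_1\cdots A_n$ onto the
cone of the permuted composite.
\item[(ii)] Tensor products of states, of effects, and of reversible maps are
again such.
\item[(iii)] $(1\otimes f)C_{AB}\subset C_A$ for $f\in E_B$, and
$f(\cdot\otimes b)\in E_A$ for $f\in E_{AB}$ and $b\in C_B$.
\end{description}
\end{defn}

We denote the set of pure states of $A$ by $P_A$. The closure $\Gamma_A$ of
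$G_A$ is a compact Lie group, with identity component $\Gamma_A^0$. The
{\bf marginal} of a state $\omega$ of $AB$ is $(1\otimes u_B)\omega$, and
$\omega$ is {\bf entangled} if it is not a convex combination of products of
states.

\begin{defn}
A theory is {\bf transitive} if each $G_A$ acts transitively on $P_A$. It has
{\bf continuous reversibility} if, in addition, each $G_A$ is connected.

A {\bf purification} of a state $\rho$ of $A$ is a pure state of some $AB$ with
marginal $\rho$. A theory satisfies the {\bf purification postulate} if every
state has a purification, and any two purifications $\Psi,\Psi'\in P_{AB}$ of
the same state satisfy $\Psi'=(1\otimes g)\Psi$ for some $g\in G_B$.
\end{defn}

A linear map $x$ on $V$ is an {\bf order derivation} of $C$ if $e^{tx}C=C$ for
all real $t$. We use the following criterion.

\begin{thm}[\cite{SV}]\label{thm:SV}
Let $(V,C,u)$ be a state space. A linear map $x$ is an order derivation of $C$
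if and only if $\xi(xv)=0$ whenever $v\in C$, $\xi\in C^*$ and $\xi(v)=0$.
\end{thm}

Two further standard facts will be needed. First, a linear bijection mapping a
nonzero closed convex subcone of $C$ onto itself has an eigenvector in that
subcone, by Brouwer's theorem. A commuting family of such maps has a common
eigenvector there, as one sees by intersecting with an eigenspace and inducting
on the dimension. Second, if $\m$ is a Lie algebra of linear maps with radical
$\mathfrak r$, then the ideal $[\m,\mathfrak r]$ consists of nilpotent maps. If
this ideal is zero, then $\m$ is {\bf reductive}, that is, the direct sum of its
center and of simple ideals \cite[Ch.~I, \S\S5.3, 6.4]{Bou}.

The remaining background is collected in one elementary proposition.

\begin{prop}\label{prop:elem}
In any theory the following hold.
\begin{description}
\item[(a)] An order derivation of $C_A$ which annihilates an interior point of
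$C_A$ is diagonalizable over $\C$, with purely imaginary eigenvalues.
\item[(b)] A product of interior points of $C_A$ and $C_B$ is interior to
$C_{AB}$, and a product of pure states is pure.
\item[(c)] The purification postulate implies that the theory is transitive.
\item[(d)] If the theory is transitive, then $P_A$ is compact and is a finite
union of $\Gamma_A^0$-orbits. Every $\Gamma_A$-invariant linear functional is a
multiple of $u_A$. There is a state $\chi_A$, interior to $C_A$, which lies in
every nonzero closed convex $\Gamma_A$-invariant subcone of $C_A$.
\end{description}
\end{prop}
\pf
(a) If $v$ is the interior point, then $e^{tx}$ preserves the order interval
$[-v,v]$, a bounded neighborhood of $0$. Hence the group $e^{tx}$ is bounded.

(b) If $-v\le x\le v$ and $-w\le y\le w$, then
\[
2(v\otimes w\pm x\otimes y)=(v+x)\otimes(w\pm y)+(v-x)\otimes(w\mp y)\in C_{AB}.
\]
This gives the first statement. Let $a,b$ be pure, and let $\omega$ be a state
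occurring in a convex decomposition of $a\otimes b$. Its two marginals are $a$
and $b$. If $f$ and $u_B-f$ are effects, then $0\le(1\otimes f)\omega\le a$, so
$(1\otimes f)\omega\in\R a$. Such $f$ span $V_B^*$. Thus
$\omega\in a\otimes V_B$, and $\omega=a\otimes b$.

(c) For $b,b'\in P_B$, both $b\otimes b$ and $b\otimes b'$ purify $b$.

(d) The set $P_A$ is a $\Gamma_A$-orbit and spans $V_A$, which gives the first
two statements. The Haar average $\chi_A=\int_{\Gamma_A}g\omega\,dg$ is the same
for all pure $\omega$, hence for all states $\omega$. An element of $C_A^*$
vanishing at $\chi_A$ vanishes on $P_A$, so $\chi_A$ is an interior point. \qed

\section{Compression of order derivations}\label{sect:compress}

In this section we work in a fixed transitive theory.

\begin{defn}
Let $L_A$ be the group of all $g\in GL(V_A)$ such that
$(g\otimes1)C_{AS}=C_{AS}$ for every system $S$. The elements of its Lie algebra
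$\m_A$ are the {\bf complete order derivations} of $A$. The center of $\m_A$ is
denoted by $\z_A$.
\end{defn}

The group $L_A$ is closed and contains $\Gamma_A$ and the positive scalars. In
particular $1\in\m_A$, and $\Gamma_A$ normalizes $\m_A$. Applying $g\otimes1$ to
a product state and taking the marginal shows that $L_A$ preserves $C_A$. By
Definition~\ref{defn:theory}(i), permutations of tensor factors respect complete
order derivations. We use this without further comment.

The following lemma plays the part of the conditional expectation formulas in
\cite{NR03}.

\begin{lem}\label{lem:slice}
$\m_A\otimes1+1\otimes\m_B\subset\m_{AB}\subset\m_A\otimes\m_B$.
\end{lem}
\pf
The first inclusion is immediate from the definition. Let $X\in\m_{AB}$,
$b\in C_B$ and $f\in E_B$, and define the compression $x\in\End V_A$ by
\[
xv=(1\otimes f)X(v\otimes b).
\]
Let $S$ be a system, and let $v\in C_{SA}$ and $\xi\in C_{SA}^*$ satisfy
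$\xi(v)=0$. By (ii) and (iii) of Definition~\ref{defn:theory}, the function
\[
t\mapsto\xi\bigl((1_{SA}\otimes f)(1_S\otimes e^{tX})(v\otimes b)\bigr)
\]
is nonnegative on $\R$, and it vanishes at $0$. Its derivative
$\xi((1_S\otimes x)v)$ at $0$ is therefore zero. By Theorem~\ref{thm:SV},
$x\in\m_A$.

The functionals $y\mapsto f(yb)$ span the dual of $\End V_B$, so
$X\in\m_A\otimes\End V_B$. By symmetry $X\in\End V_A\otimes\m_B$, and the
intersection of these two spaces is $\m_A\otimes\m_B$. \qed

\begin{lem}\label{lem:red}
The Lie algebra $\m_A$ is reductive.
\end{lem}
\pf
Let $\n=[\m_A,\mathfrak r]$, where $\mathfrak r$ is the radical. By Engel's
theorem $\n$ has a chain of ideals $0=\n_0\subset\cdots\subset\n_k=\n$, each of
codimension one in the next. Let $C_j$ be the cone of elements of $C_A$
annihilated by $\n_j$. Suppose $C_j\ne0$, and take $x\in\n_{j+1}\setminus\n_j$.
Then $e^x$ maps $C_j$ onto itself, so it has an eigenvector in $C_j$. Since $x$
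is nilpotent, it annihilates this vector, and $C_{j+1}\ne0$. Thus $C_k\ne0$.

As $\Gamma_A$ normalizes $\n$, the cone $C_k$ is $\Gamma_A$-invariant and
contains $\chi_A$. By Proposition~\ref{prop:elem}(a), every element of $\n$ is
diagonalizable as well as nilpotent. Hence $\n=0$. \qed

\medskip

We next show that either of our two hypotheses excludes classical degrees of
freedom.

\begin{lem}\label{lem:center}
Suppose that $P_A$ is connected, or that every state of $A$ has a purification.
Then
\begin{equation}\label{eq:center}
\z_A=\R1\oplus\z_A^0,\qquad\mbox{where }\z_A^0=\{z\in\z_A:z\chi_A=0\}.
\end{equation}
\end{lem}
\pf
For a real linear functional $\beta$ on $\z_A$, let $V_A^\beta$ be the space of
real vectors in the sum of those joint generalized eigenspaces of $\z_A$ whose
weights have real part $\beta$. Then $V_A=\bigoplus_\beta V_A^\beta$, and
$\Gamma_A$ permutes the summands.

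We claim that, for any system, every pure state lies in one summand. Choose
$z\in\z_A$ at which the finitely many $\beta$ with $V_A^\beta\ne0$ take distinct
values, and let $a\in P_A$. Since $e^{tz}$ permutes the extreme rays of $C_A$,
the states $e^{tz}a/u_A(e^{tz}a)$ are pure. As $t\to\infty$ they have a cluster
point in the compact set $P_A$. Among the nonzero components of $e^{tz}a$, the
one with the largest $\beta(z)$ dominates the others exponentially, so this
cluster point lies in a single summand. The claim follows by transitivity.

Under either hypothesis there is only one nonzero summand. If $P_A$ is
connected, this is clear from the claim. For the other case, note that
$\z_A\otimes1\subset\z_{AB}$ by Lemma~\ref{lem:slice}. Hence each summand of
$V_{AB}$ lies in some $V_A^\beta\otimes V_B$. By the claim for $AB$, every state
of $A$ which has a purification lies in some $V_A^\beta$. But $C_A$ cannot be
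covered by finitely many proper subspaces.

The one remaining functional is $\beta(z)=\tr z/\dim V_A$. The commuting maps
$e^z$, $z\in\z_A$, have a common eigenvector in $C_A$. Its weight is real, so it
equals $\beta$. Therefore the $\Gamma_A$-invariant cone
\[
\{v\in C_A: zv=\beta(z)v\mbox{ for all }z\in\z_A\}
\]
is nonzero, and it contains $\chi_A$. \qed

\section{Associativity and factorization}\label{sect:assoc}

In this section we assume that the theory is transitive and that
(\ref{eq:center}) holds for every system. By Lemma~\ref{lem:center} and
Proposition~\ref{prop:elem}(c), this is so under the purification postulate and
under continuous reversibility.

Let $\M_A$, $\Z_A$ and $\Z_A^0$ be the complexifications of $\m_A$, $\z_A$ and
$\z_A^0$, acting on $V_A^\C$. A bar denotes complex conjugation with respect to
$\End V_A$. By Proposition~\ref{prop:elem}(a), the elements of $\Z_A^0$ are
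simultaneously diagonalizable and have trace zero.

\begin{defn}
A {\bf probe} is a pair $\alpha=(R,\ft)$, where $R$ is a system and $\ft$ is a
simple ideal of $\M_R$. Its conjugate is $\bar\alpha=(R,\bar\ft)$. For each
system $A$, put
\[
\A_A^\alpha=\{x\in\End V_A^\C:x\otimes\ft\subset\M_{AR}\}.
\]
\end{defn}

\begin{prop}\label{prop:assoc}
$\A_A^\alpha$ is an ideal of $\M_A$, normalized by $L_A$. It is also a unital
associative subalgebra of $\End V_A^\C$, isomorphic to $M_n(\C)$ for some
$n\ge1$.
\end{prop}
\pf
Write $\A=\A_A^\alpha$. By Lemma~\ref{lem:slice}, $1\in\A\subset\M_A$. For
$g\in L_A$, the map $g\otimes1$ lies in $L_{AR}$ and so normalizes $\M_{AR}$.
Hence $g$ normalizes $\A$, and $\A$ is an ideal.

For $x\in\A$ and $y,y'\in\ft$,
\begin{equation}\label{eq:square}
[x\otimes y,\,x\otimes y']=x^2\otimes[y,y'].
\end{equation}
Since $[\ft,\ft]=\ft$, it follows that $x^2\in\A$. The identity
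\[
2xx'=[x,x']+(x+x')^2-x^2-x'^2
\]
now shows that $\A$ is closed under multiplication.

As an ideal of a reductive Lie algebra, $\A$ is the direct sum of $\A\cap\Z_A$
and some simple ideals. Thus $\A\cap\Z_A$ is the center of the associative
algebra $\A$. If $z\in\A\cap\Z_A^0$, then all the powers $z^k$, $k\ge1$, lie in
this center and annihilate $\chi_A$. They belong to $\Z_A^0$, so they have trace
zero. Hence $z$ is nilpotent, and being diagonalizable, it is zero. By
(\ref{eq:center}),
\begin{equation}\label{eq:scalar}
\A\cap\Z_A=\C1.
\end{equation}
So $\A$ is the sum of $\C1$ and a semisimple Lie algebra. By Weyl's theorem the
faithful $\A$-module $V_A^\C$ is completely reducible. Therefore $\A$ is a
semisimple algebra with center $\C1$, that is, a full matrix algebra. \qed

\medskip

In particular, $\A_A^\alpha$ is either $\C1$ or the sum of $\C1$ and one simple
ideal of $\M_A$. Two such algebras are therefore equal, or else they commute and
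intersect in $\C1$.

\begin{lem}\label{lem:mult}
$\A_{AB}^\alpha=\A_A^\alpha\otimes\A_B^\alpha$. If
$\A_A^\alpha=\A_A^\beta\ne\C1$ for one system $A$, then $\A_B^\alpha=\A_B^\beta$
for every system $B$.
\end{lem}
\pf
Let $\alpha=(R,\ft)$. By the first inclusion of Lemma~\ref{lem:slice}, the
algebra $\A_{AB}^\alpha$ contains $\A_A^\alpha\otimes1$ and
$1\otimes\A_B^\alpha$, hence their product. Conversely, write
$X\in\A_{AB}^\alpha$ as $\sum x_j\otimes b_j$ with the $b_j$ linearly
independent. For $y\in\ft$ we have
\[
\sum_j x_j\otimes y\otimes b_j\in\M_{ARB}\subset\M_{AR}\otimes\M_B,
\]
so each $x_j$ lies in $\A_A^\alpha$. The same argument applies to the second
factor, and the equality follows.

Under the hypothesis of the second statement, $\A_{AB}^\alpha$ and
$\A_{AB}^\beta$ have a non-scalar element in common. They are then equal, and so
$\A_B^\alpha=\A_B^\beta$. \qed

\begin{lem}\label{lem:conj}
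If $\A_A^\alpha\ne\C1$, then
$\A_A^{\bar\alpha}=\overline{\A_A^\alpha}\ne\A_A^\alpha$.
\end{lem}
\pf
The equality is clear. If $\A_A^\alpha\cong M_n(\C)$ were self-conjugate, its
real elements would form a copy of $M_n(\R)$ or $M_{n/2}(\mathbb H)$ inside
$\m_A$. As $n\ge2$, this copy would contain an idempotent $q\ne0$ and an element
$J=qJq$ with $J^2=-q$. Both
\[
q=\lim_{t\to\infty}e^{-t(1-q)}\quad\mbox{and}\quad -q=e^{\pi J}q
\]
would then map $C_A$ into itself. This forces $q=0$, a contradiction. \qed

\medskip

Discard the probes $\alpha$ for which $\A_A^\alpha=\C1$ for all $A$, and identify
two probes if they give the same algebra for every system. By
Lemma~\ref{lem:conj}, the resulting classes come in conjugate pairs. Let $I$ be
a set containing one probe from each pair. It may be empty. By
Lemmas~\ref{lem:mult} and~\ref{lem:conj}, for a fixed $A$ the non-scalar algebras
among the $\A_A^\alpha$ and $\A_A^{\bar\alpha}$, $\alpha\in I$, are pairwise
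distinct. So they commute, and there are finitely many of them.

These algebras account for all interactions.

\begin{prop}\label{prop:inter}
For all systems $A$ and $B$,
\[
\M_{AB}=\M_A\otimes1+1\otimes\M_B+
\sum_{\alpha\in I}\bigl(\A_{AB}^\alpha+\A_{AB}^{\bar\alpha}\bigr).
\]
\end{prop}
\pf
We must show that $\M_{AB}$ is contained in the right side. By
Lemma~\ref{lem:slice}, $\M_{AB}$ is a submodule of $\M_A\otimes\M_B$ for the
adjoint action of $[\M_A,\M_A]\oplus[\M_B,\M_B]$. The isotypic components of
$\M_A\otimes\M_B$ are
\[
\s\otimes\ft,\qquad\Z_A\otimes\ft,\qquad\s\otimes\Z_B,\qquad\Z_A\otimes\Z_B,
\]
where $\s$ and $\ft$ run through the simple ideals of $\M_A$ and $\M_B$. Hence
$\M_{AB}$ is the sum of its intersections with these spaces, which we consider
in turn.

The module $\s\otimes\ft$ is irreducible. Suppose it lies in $\M_{AB}$, and let
$\alpha=(B,\ft)$. Then $\s\subset\A_A^\alpha$. The ideal $\A_{AB}^\alpha$
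contains $\s\otimes1$, so it contains
$[\s\otimes1,\s\otimes\ft]=\s\otimes\ft$. The probe $\alpha$ is identified with
a member of $I$ or with the conjugate of one.

By Schur's lemma, the intersection with $\Z_A\otimes\ft$ has the form
$Z\otimes\ft$ for a subspace $Z$ of $\Z_A$. By (\ref{eq:scalar}) for the probe
$(B,\ft)$, we have $Z=\C1$. The case of $\s\otimes\Z_B$ is symmetric.

The last intersection is the complexification of
$\m_{AB}\cap(\z_A\otimes\z_B)$. After subtracting an element of
$\z_A\otimes1+1\otimes\z_B$, a member $X$ of this space lies in
$\z_A^0\otimes\z_B^0$. Its eigenvalues are sums of products of two imaginary
numbers, so they are real. On the other hand, $X$ annihilates the interior point
$\chi_A\otimes\chi_B$ of $C_{AB}$. By Proposition~\ref{prop:elem}(a), $X=0$. \qed

\medskip

We now transfer this information to the cones. A {\bf frame} for $A$ is a linear
identification
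\[
V_A=\Bigl(\bigotimes_{\alpha\in I}\Herm(H_A^\alpha)\Bigr)\otimes W_A
\]
under which $\A_A^\alpha$ is the algebra of left multiplications on
$\Herm(H_A^\alpha)^\C=B(H_A^\alpha)$. Here all but finitely many of the Hilbert
spaces $H_A^\alpha$ are one dimensional. The frame is {\bf normalized} if
$u_A=(\bigotimes_\alpha\tr)\otimes u_A^0$ for a functional $u_A^0$ on $W_A$. By
Lemma~\ref{lem:mult}, the tensor product of normalized frames for $A$ and $B$ is
a normalized frame for $AB$, with the spaces $H_A^\alpha\otimes H_B^\alpha$ and
$W_A\otimes W_B$.

\begin{prop}\label{prop:factor}
Every system $A$ has a normalized frame. In any normalized frame there is a
state space $N_A=(W_A,C_A^0,u_A^0)$ such that the state space of $A$ is
\[
\Bigl({\bigotimes_{\alpha\in I}}^{\min}\Q(H_A^\alpha)\Bigr)\mint N_A,
\]
and every element of $\Gamma_A$ has the form
$(\bigotimes_\alpha\Ad U_\alpha)\otimes g^0$ with $U_\alpha$ unitary.
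\end{prop}
\pf
We omit the subscript $A$. The compact group $\Gamma$ acts on the matrix algebra
$\A^\alpha$ by automorphisms. So we may identify $\A^\alpha$ with $B(H^\alpha)$
in such a way that $\Gamma$ acts by unitary conjugations. The commuting matrix
algebras $\A^\alpha$ and $\A^{\bar\alpha}$ generate their tensor product. Sending
$x\bar y$, for $x,y\in\A^\alpha$, to the map $\rho\mapsto x\rho y^*$ identifies
the real elements of this tensor product with
$\End_\R(\bigotimes_\alpha\Herm(H^\alpha))$. Every unital module over this
algebra is a multiple of the standard one, so we obtain a frame.

Consider any frame. For $x\in\A^\alpha$ we have $x+\bar x\in\m$, and
$e^{x+\bar x}=\Ad e^x$. Hence $L$ contains $\Ad T$ for every
$T\in GL(H^\alpha)$. An element $g\in\Gamma$ acts on $\A^\alpha$ as conjugation
by some $T_\alpha$ and, being real, on $\A^{\bar\alpha}$ as conjugation by
$\bar T_\alpha$. Then $g\,(\bigotimes_\alpha\Ad T_\alpha)^{-1}$ commutes with all
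these algebras, so that
\begin{equation}\label{eq:form}
g=\Bigl(\bigotimes_\alpha\Ad T_\alpha\Bigr)\otimes g^0 .
\end{equation}

In the frame constructed above, the $T_\alpha$ can be taken unitary. So $\Gamma$
normalizes the compact subgroup $\mathcal U$ of $L$ formed by the unitary
conjugations on the factors $\Herm(H^\alpha)$. The average of $u$ over
$\mathcal U$ is nonzero and $\Gamma$-invariant, hence a multiple of $u$. Thus $u$
is $\mathcal U$-invariant, which means that the frame is normalized. In any
normalized frame, the equation $u\circ g=u$ forces each $T_\alpha^*T_\alpha$ in
(\ref{eq:form}) to be a scalar. This proves the last statement.

It remains to find the cone. Let $a$ be a pure state. Since $a\ne0$, we can
choose rank one projections $\psi_\alpha\in B(H^\alpha)$, one after another, so
that $Ta\neq0$, where $T=(\bigotimes_\alpha\Ad\psi_\alpha)\otimes1$. The map $T$
is a limit of elements of $L$, which permute the extreme rays of $C$. Since $P$
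is compact, $Ta/u(Ta)$ is a pure state. It has the form
\begin{equation}\label{eq:pure}
\Bigl(\bigotimes_\alpha\psi_\alpha\Bigr)\otimes w,\qquad w\in W .
\end{equation}
By (\ref{eq:form}) and transitivity, every pure state has this form, for some
rank one projections $\psi_\alpha$. Let $C^0$ be the set of those $w$ for which
(\ref{eq:pure}) lies in $C$. It does not depend on the $\psi_\alpha$, because
$\mathcal U\subset L$. Then $(W,C^0,u^0)$ is a state space, and $C$ is generated
by the vectors (\ref{eq:pure}) with $w\in C^0$. \qed

\section{Main result}\label{sect:main}

We keep the assumptions of section~\ref{sect:assoc} for one more proposition.

\begin{prop}\label{prop:comp}
Choose normalized frames for $A$ and $B$, and use their tensor product for $AB$.
Then every pure state of $AB$ has the form
\begin{equation}\label{eq:purecomp}
\Bigl(\bigotimes_{\alpha\in I}\psi_\alpha\Bigr)\otimes w,
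\end{equation}
where $\psi_\alpha$ is a pure state of $\Q(H_A^\alpha\otimes H_B^\alpha)$ and
$w\in W_A\otimes W_B$. Every element of $\Gamma_{AB}^0$ has the form
\begin{equation}\label{eq:mapcomp}
\Bigl(\bigotimes_{\alpha\in I}\Ad U_\alpha\Bigr)\otimes g\otimes h,
\end{equation}
where $U_\alpha$ is a unitary on $H_A^\alpha\otimes H_B^\alpha$, and $g$ and $h$
are automorphisms of $N_A$ and $N_B$.
\end{prop}
\pf
The first statement is Proposition~\ref{prop:factor} for $AB$. For the second,
let $\n_A$ be the set of $x\in\End W_A$ with $1\otimes x\in\m_A$. These are order
derivations of $C_A^0$. The center of $\M_A$, and those simple ideals which lie
in no $\A_A^\alpha$ or $\A_A^{\bar\alpha}$, commute with all these algebras.
Hence they act on $W_A$ alone, and
\[
\M_A=\n_A^\C+\sum_{\alpha\in I}\bigl(\A_A^\alpha+\A_A^{\bar\alpha}\bigr).
\]
The same holds for $B$. Taking real parts in Proposition~\ref{prop:inter}, we
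find that $\m_{AB}$ is the sum of the commuting subalgebras $\n_A$, $\n_B$ and
$\{x+\bar x:x\in\A_{AB}^\alpha\}$, $\alpha\in I$.

So each element of the identity component of $L_{AB}$ has the form
(\ref{eq:mapcomp}), with $U_\alpha$ invertible, $gC_A^0=C_A^0$ and
$hC_B^0=C_B^0$. If it preserves the product functional $u_{AB}$, then each factor
preserves its own functional up to a positive scalar. These scalars have product
$1$ and can be removed. \qed

\medskip

We can now prove the characterization by purification.

\begin{thm}\label{thm:main}
Suppose that a theory satisfies the purification postulate and at least one of
the following conditions.
\begin{description}
\item[(a)] It has countably many systems.
\item[(b)] There are a nontrivial system $A$ and a system $B$ such that every
state of $A$ has a purification in $P_{AB}$.
\item[(c)] Some $\Gamma_{AB}^0$ contains a map which is not a tensor product of
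maps on $V_A$ and $V_B$.
\end{description}
Then it is complex quantum theory. That is, for each system $A$ there are a
complex Hilbert space $H_A$ and an isomorphism $\phi_A$ of the state space of $A$
onto $\Q(H_A)$, such that $\phi_A\otimes\phi_B$ is an isomorphism of the state
space of $AB$ onto $\Q(H_A\otimes H_B)$ for all $A$ and $B$. Under $\phi_A$, the
group $G_A$ consists of all unitary conjugations, and the cone $E_A$ consists of
all positive functionals.
\end{thm}
\pf
We may assume that some system is nontrivial. The results of
section~\ref{sect:assoc} apply, and we fix a normalized frame for each system.

We show first that $I\ne\emptyset$. Otherwise $N_A$ is the state space of $A$,
and by (\ref{eq:mapcomp}) each $\Gamma_{AB}^0$ consists of products $g\otimes h$
of automorphisms. This contradicts (c). Moreover, let $A$ be nontrivial, and
give $V_A$ a Euclidean norm invariant under the automorphisms of its state
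space. The norm of the marginal is then constant on each $\Gamma_{AB}^0$-orbit,
and $P_{AB}$ consists of finitely many such orbits. So the states of $A$ which
have a purification in $P_{AB}$ lie on finitely many spheres. They form a set of
Lebesgue measure zero in the hyperplane $u_A=1$. Countably many such sets cannot
cover the states of $A$, and this contradicts both (a) and (b).

Now let $A$ be any system. The marginal of (\ref{eq:purecomp}) is an elementary
tensor in $(\bigotimes_\alpha\Herm(H_A^\alpha))\otimes W_A$. Since every state
has a purification, the cone $C_A$, which has interior points, consists of
elementary tensors. It follows that at most one of the spaces
$\Herm(H_A^\alpha)$, $W_A$ has dimension greater than one.

Fix $\alpha\in I$ and a system $S$ with $\dim H_S^\alpha>1$, and apply the last
conclusion to $AS$ in the product frame. Since
$\dim(H_A^\alpha\otimes H_S^\alpha)>1$, the space $W_A$ and all the $H_A^\beta$
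with $\beta\ne\alpha$ are one dimensional. Put $H_A=H_A^\alpha$. By
Proposition~\ref{prop:factor}, the frame is an isomorphism $\phi_A$ onto
$\Q(H_A)$, and $G_A$ consists of unitary conjugations. The same proposition,
applied to product frames, gives the statement about $\phi_A\otimes\phi_B$ and
its analog for any finite number of factors.

Let $U$ be a unitary on $H_A$, and let $\Psi$ be a maximally entangled pure state
of $\Q(H_A\otimes H_A)$. Then $\Psi$ and $(1\otimes\Ad U)\Psi$ have the same
marginal, so the latter equals $(1\otimes g)\Psi$ for some $g\in G_A$. As $\Psi$
has full rank as an element of $V_A\otimes V_A$, we get $g=\Ad U$. Thus $G_A$
contains all unitary conjugations, in any normalized frame.

Finally, identify effects with positive operators by means of the trace. Since
$E_A$ has interior points, it contains an operator $f$ whose largest eigenvalue
is simple. Let $(e_j)$ be an orthonormal basis of eigenvectors of $f$, and let
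$\psi$ be the projection onto $\C e_1$. Choose a unitary $U$ on
$H_A^{\otimes k}$ taking $e_j\otimes e_1^{\otimes(k-1)}$ to $e_j^{\otimes k}$ for
all $j$. By Definition~\ref{defn:theory},
\[
\rho\mapsto\tr\bigl(f^{\otimes k}\,U(\rho\otimes\psi^{\otimes(k-1)})U^*\bigr)
=\tr(f^k\rho)
\]
is an effect of $A$. So the closed cone $E_A$ contains the rank one projection
$\lim_k f^k/\|f\|^k$. By unitary invariance it contains every rank one
projection, and hence every positive operator. \qed

\medskip

Our second theorem does not assume purification.

\begin{thm}\label{thm:second}
Suppose that a theory has continuous reversibility. Then there is a set $I$ with
the following property. Each system $A$ has complex Hilbert spaces $H_A^\alpha$,
$\alpha\in I$, all but finitely many of them one dimensional, and a state space
$N_A$, such that the state space of $A$ can be identified with
\[
\Bigl({\bigotimes_{\alpha\in I}}^{\min}\Q(H_A^\alpha)\Bigr)\mint N_A .
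\]
Under the tensor product of these identifications, the state space of $AB$ is
\[
\Bigl({\bigotimes_{\alpha\in I}}^{\min}\Q(H_A^\alpha\otimes H_B^\alpha)\Bigr)
\mint N_A\mint N_B ,
\]
and every reversible map of $AB$ has the form {\rm(\ref{eq:mapcomp})}.
\end{thm}
\pf
Each $P_A$ is connected, so the results of section~\ref{sect:assoc} apply. The
first statement is Proposition~\ref{prop:factor}, and the last one follows from
Proposition~\ref{prop:comp}, since $\Gamma_{AB}$ is connected.

By Proposition~\ref{prop:elem}(b) and transitivity, every pure state of $AB$ is
the image of a product of pure states under a map (\ref{eq:mapcomp}). So in
(\ref{eq:purecomp}) the vector $w$ is a product of states of $N_A$ and $N_B$.
Conversely, every such product lies in $C_{AB}^0$, because products of states
are states. Hence $N_{AB}=N_A\mint N_B$, and Proposition~\ref{prop:factor} for
$AB$ completes the proof. \qed

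\medskip

We give two applications. The first removes the assumption on the shape of the
state space from the results on balls mentioned in the introduction, for
theories in the sense of Definition~\ref{defn:theory}.

\begin{cor}
In a theory with continuous reversibility, suppose that $AB$ has an entangled
state, and that the state space of $A$ is not a minimal tensor product of two
nontrivial state spaces. Then the state space of $A$ is $\Q(H)$ for some $H$. In
particular, if $AB$ has an entangled state and the set of states of $A$ is
strictly convex, then this set is a three dimensional ball.
\end{cor}
\pf
By Theorem~\ref{thm:second}, entanglement requires $\dim H_A^\alpha>1$ for some
$\alpha$. The other factors of $A$ must then be trivial. A minimal tensor product
of two nontrivial state spaces has a proper face with more than one point,
obtained by fixing a pure state of one factor. So does $\Q(H)$ if $\dim H>2$.
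\qed

\medskip

A {\bf measurement} on $A$ is a finite family of effects with sum $u_A$.

\begin{cor}\label{cor:bell}
In a theory with continuous reversibility, let $\omega$ be a state of $AB$, and
let $(f_{x,i})_i$ and $(f'_{y,j})_j$ be measurements on $A$ and $B$, indexed by
$x$ and $y$. Then there are a density operator $\rho$ on a finite dimensional
Hilbert space $H\otimes H'$, and positive operator valued measures $(F_{x,i})_i$
on $H$ and $(F'_{y,j})_j$ on $H'$, such that
\[
(f_{x,i}\otimes f'_{y,j})(\omega)=\tr\bigl((F_{x,i}\otimes F'_{y,j})\rho\bigr)
\quad\mbox{for all }x,y,i,j.
\]
\end{cor}
\pf
Correlations of the required form are closed under finite convex combinations,
by taking direct sums. So by Theorem~\ref{thm:second} we may assume that
$\omega=\rho\otimes w\otimes w'$. Here $w$ and $w'$ are states of $N_A$ and
$N_B$, and $\rho$ is a density operator on $H\otimes H'$, where
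$H=\bigotimes_\alpha H_A^\alpha$ and $H'=\bigotimes_\alpha H_B^\alpha$.

For $f\in E_A$, define $F\in\Herm(H)$ by $f(\sigma\otimes w)=\tr(F\sigma)$, and
proceed similarly for $B$. Then $u_A$ corresponds to the identity and the
displayed formula holds. It remains to show that $F\ge0$. Let $\Phi$ be the
product over $\alpha$ of the standard maximally entangled states on
$H_A^\alpha\otimes H_A^\alpha$. Then $\Phi\otimes w\otimes w$ is a state of $AA$.
Applying $1\otimes f$ to it gives $(\dim H)^{-1}F^{\mathsf T}\otimes w\in C_A$.
Since $1\otimes u_A^0$ maps $C_A$ into the positive operators on $H$, we get
$F^{\mathsf T}\ge0$, and hence $F\ge0$. \qed

\begin{rem}
Theorem~\ref{thm:main} leaves open only theories with uncountably many systems
in which both {\rm(b)} and {\rm(c)} fail. We know of no such theory that has a
nontrivial system and satisfies the purification postulate.

Our proofs use composites of three or more systems, whereas the theorem on balls
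in \cite{MMPA} involves only two. It would be worth knowing whether the
description of $AB$ in Theorem~\ref{thm:second} follows from hypotheses on $A$,
$B$ and $AB$ alone. The method also says nothing about transitive theories with
finite groups, such as the theory of stabilizer states and Clifford unitaries.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BUW} H. Barnum, C. Ududec and J. van de Wetering, {\it Self-duality and
Jordan structure of quantum theory follow from homogeneity and pure
transitivity}, arXiv:2306.00362.

\bibitem{BW} H. Barnum and A. Wilce, {\it Local tomography and the Jordan
structure of quantum theory}, Found. Phys. {\bf 44} (2014), 192--212.

\bibitem{Bou} N. Bourbaki, {\it Lie groups and Lie algebras, Chapters 1--3},
Springer, 1989.

\bibitem{CDP10} G. Chiribella, G. M. D'Ariano and P. Perinotti, {\it
Probabilistic theories with purification}, Phys. Rev. A {\bf 81} (2010), 062348.

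\bibitem{CDP11} G. Chiribella, G. M. D'Ariano and P. Perinotti, {\it
Informational derivation of quantum theory}, Phys. Rev. A {\bf 84} (2011),
012311.

\bibitem{Con} A. Connes, {\it Caract\'erisation des espaces vectoriels ordonn\'es
sous-jacents aux alg\`ebres de von Neumann}, Ann. Inst. Fourier {\bf 24} (1974),
121--155.

\bibitem{GM} T. D. Galley and Ll. Masanes, {\it Any modification of the Born rule
leads to a violation of the purification and local tomography principles},
Quantum {\bf 2} (2018), 104.

\bibitem{GP} E. Grgin and A. Petersen, {\it Algebraic implications of
composability of physical systems}, Comm. Math. Phys. {\bf 50} (1976), 177--188.

\bibitem{GMCD} D. Gross, M. M\"uller, R. Colbeck and O. C. O. Dahlsten, {\it All
reversible dynamics in maximally nonlocal theories are trivial}, Phys. Rev. Lett.
{\bf 104} (2010), 080402.

\bibitem{HO} H. Hanche-Olsen, {\it JB-algebras with tensor products are
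C*-algebras}, Lecture Notes in Math. {\bf 1132}, Springer, 1985, 223--229.

\bibitem{Har} L. Hardy, {\it Quantum theory from five reasonable axioms},
arXiv:quant-ph/0101012.

\bibitem{KM} M. Krumm and M. P. M\"uller, {\it Quantum computation is the unique
reversible circuit model for which bits are balls}, npj Quantum Inf. {\bf 5}
(2019), 7.

\bibitem{MM} Ll. Masanes and M. P. M\"uller, {\it A derivation of quantum theory
from physical requirements}, New J. Phys. {\bf 13} (2011), 063001.

\bibitem{MMPA} Ll. Masanes, M. P. M\"uller, D. P\'erez-Garc\'{\i}a and
R. Augusiak, {\it Entanglement and the three-dimensionality of the Bloch ball},
J. Math. Phys. {\bf 55} (2014), 122203.

\bibitem{NR03} M. Neal and B. Russo, {\it Operator space characterizations of
C*-algebras and ternary rings}, Pacific J. Math. {\bf 209} (2003), 339--364.

\bibitem{NR14} M. Neal and B. Russo, {\it A holomorphic characterization of
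operator algebras}, Math. Scand. {\bf 115} (2014), 229--268.

\bibitem{RT} M. Roelands and S. Tiersma, {\it An order-theoretic characterization
of JB-algebras}, arXiv:2507.09526.

\bibitem{SV} H. Schneider and M. Vidyasagar, {\it Cross-positive matrices}, SIAM
J. Numer. Anal. {\bf 7} (1970), 508--519.

\bibitem{SSC} J. H. Selby, C. M. Scandolo and B. Coecke, {\it Reconstructing
quantum theory from diagrammatic postulates}, Quantum {\bf 5} (2021), 445.

\bibitem{Tie} S. Tiersma, {\it An order-theoretic characterization of
C*-algebras}, arXiv:2604.16904.

\bibitem{TMSM} G. de la Torre, Ll. Masanes, A. J. Short and M. P. M\"uller, {\it
Deriving quantum theory from its local structure and reversibility}, Phys. Rev.
Lett. {\bf 109} (2012), 090403.

\end{thebibliography}

\end{document}
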